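# Stably irrational complete intersections of quadrics and cubics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general complex complete intersection of $r$ hypersurfaces of degree at least two, not all quadrics, is stably irrational in every positive dimension $n\le 2^r+r-2$. For $r\ge4$ quadrics we prove stable irrationality for $n\le 2r-1$, and also in a range growing faster than $r^{6/5}$. It follows that in every dimension $n\ge 6$ there is a family of smooth Fano complete intersections with both rational and stably irrational members.

## 1. Introduction

Let $X\subset\mathbb P^{n+r}_{\mathbb C}$ be a very general complete intersection of dimension $n\geq 1$ and multidegree $(d_1,\dots,d_r)$, with all $d_i\ge2$. We ask when $X$ is stably rational.

### Previous results

Schreieder [Sch] proved that very general hypersurfaces of dimension $n\ge3$ and degree at least $\log_2n+2$ are stably irrational. Nicaise–Ottem [NO] and Lange–Zhang [LZ] extended this to complete intersections with an equation of large degree. Recently Hotchkiss [Ho] treated degree at least five in all dimensions, and Böhning–von Bothmer–Pirutka–Zhang [BBPZ] treated quartics. Liang–Xu [LX, Corollary 1.7] cover all complete intersections with some $d_i\ge4$.

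This leaves the intersections of quadrics and cubics. Threefolds are settled by [HT] and [EGS]. In higher dimension, the known stably irrational cases include:

- three quadrics in $\mathbb P^7$, by Hassett–Pirutka–Tschinkel [HPT];
- types $(2,3)$ in $\mathbb P^6$ and $(3,3)$ in $\mathbb P^7$, and $r$ quadrics with $4\le n\le r+1$, by Nicaise–Ottem [NO];
- four quadrics in $\mathbb P^{10}$, by Ottem [Ot], who uses this case to improve the bound of [NO] in higher dimension.

See also [CL] and [LZ]. In all results known to me for degrees at most three, $n$ is bounded by a linear function of $r$.

### New results

A smooth projective variety $X$ is *universally $\mathrm{CH}_0$-trivial* if $\deg:\mathrm{CH}_0(X_F)\to\mathbb Z$ is an isomorphism for every extension $F$ of its ground field. Retract rational varieties, and in particular stably rational ones, have this property [CTP, Lemme 1.5].

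**Theorem A.** *If some $d_i\ge3$ and*
$$n\le 2^r+r-2,$$
*then $X$ is not universally $\mathrm{CH}_0$-trivial. In particular it is neither stably nor retract rational.*

For example, this covers type $(2,2,3)$ up to dimension $9$, and nine quadrics and one cubic up to dimension $1032$.

No exponential bound holds for quadrics alone: a general intersection of $r\geq2$ quadrics is rational once $n\ge r(r+1)/2-1$ (see §7). Put
$$\gamma=\log_2(4/\sqrt3)=1.2075\ldots$$

**Theorem B.** *Let $r\ge4$ and $n\ge3$. A very general intersection of $r$ quadrics in $\mathbb P^{n+r}$ is not universally $\mathrm{CH}_0$-trivial if*

1. *$n\le 2r-1$, or*
2. *$n\le r^{\gamma}/33$.*

In particular, a very general intersection of four quadrics in $\mathbb P^{11}$ is stably irrational. For four quadrics, only $\mathbb P^{12}$ now remains undecided.

**Corollary C.** *Let $n\ge6$ and $r=\lfloor n/2\rfloor+1$. The smooth complete intersections of $r$ quadrics in $\mathbb P^{n+r}$ form a family of Fano $n$-folds of Picard rank one with both rational and stably irrational members.*

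The next corollary extends Schreieder's theorem on small slopes to all multidegrees.

**Corollary D.** *If $d_1+\dots+d_r\ge60\,n^{5/6}$, then $X$ is neither stably nor retract rational.*

These results say nothing new about cubic hypersurfaces. For quadrics they leave a gap between the exponents $\gamma$ and $2$.

### Method

We use the key idea of [HPT]: pass to a birational model of the complete intersection, and specialize that model to a reference quadric bundle carrying an obstruction. Our reference varieties are variants of those in [CTO], [HPT2] and [Sch]. The use of non-proper families follows [LS] and [LZ]. From [BBPZ] we take the idea of rescaling, with different weights, nonlinear coordinates normal to an embedded torus.

The quartics used in [BBPZ] to produce the quadratic form are singular along the torus. Our main observation, Proposition 3.4, is that a much weaker triangular condition suffices. This condition can be met by cubics (§4), and by quadrics with monomial multipliers (§6). The counting argument in §6 was inspired by the graphs of Alon–Moitra–Sudakov [AMS].

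## 2. Specialization of affine systems

A *ground field* is an algebraically closed extension of $\mathbb C$ with the cardinality of the continuum. For a field $F$, write $F\{\!\{\tau\}\!\}=\bigcup_eF(\!(\tau^{1/e})\!)$. If $k$ is a ground field, so is $k\{\!\{\tau\}\!\}$.

**Definition 2.1.** Let $M$ be a smooth affine variety over a ground field $k$. Let $G=(G_1,\dots,G_r)$ be regular functions on $M$, with zero scheme $U$. We call $G$ *obstructed* if there are a field $F\supset k$ and a point $P\in U(F)$ such that

- $dG_1,\dots,dG_r$ are linearly independent at $P$, and
- $[P]\ne0$ in $\mathrm{CH}_0(U_F)$.

We use two elementary operations.

*Elimination.* Suppose that $dG_1,\dots,dG_{r-1}$ are independent along an affine open subvariety $Z$ of $\{G_1=\dots=G_{r-1}=0\}$. If $G_r|_Z$ is obstructed, then so is $G$. Indeed, restriction to an open subscheme is a homomorphism on $\mathrm{CH}_0$.

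*Padding.* Adding a new variable $u$ and the equation $u=0$ preserves both $U$ and the property of being obstructed.

**Lemma 2.2.** *Let $G_1,\dots,G_r\in\mathcal O(M)[\tau]$. If $G|_{\tau=0}$ is obstructed over $k$, then $G$ is obstructed over $k\{\!\{\tau\}\!\}$.*

*Proof.* Choose $F$ and $P$ for $G|_{\tau=0}$, and let $\mathcal U$ be the zero scheme of $G$ over $F[\![\tau]\!]$. By Hensel's lemma, $P$ lifts to a section of $\mathcal U$. The differentials remain independent at its generic point $P'$.

If $[P']$ vanished over $F\{\!\{\tau\}\!\}$, it would vanish over some $F(\!(\tau^{1/e})\!)$. The specialization homomorphism on Chow groups [Fu, §20.3], which does not require properness, sends $[P']$ to $[P]\neq0$. This is a contradiction. ∎

**Proposition 2.3.** *Let $n\ge1$. Suppose that over some ground field there is an obstructed system $G_1,\dots,G_r$ on $\mathbb A^{n+r}$ with $\deg G_i\le d_i$. Then a very general complex complete intersection of multidegree $(d_1,\dots,d_r)$ in $\mathbb P^{n+r}$ is not universally $\mathrm{CH}_0$-trivial.*

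*Proof.* Homogenize $G_i$ to degree $d_i$. Choose forms $H_i$ of degrees $d_i$ defining a smooth complete intersection. The forms $(1-\tau)G_i+\tau H_i$ define a smooth complete intersection $Y$ over $k'=k\{\!\{\tau\}\!\}$. By Lemma 2.2, its affine part $U$ has $\mathrm{CH}_0(U_F)\ne0$ for some $F\supset k'$.

Since $n\ge1$, there is a $k'$-point of $Y$ at infinity. If $Y$ were universally $\mathrm{CH}_0$-trivial, this point would generate $\mathrm{CH}_0(Y_F)$, and $\mathrm{CH}_0(U_F)$ would vanish. So $Y$ is not universally $\mathrm{CH}_0$-trivial.

An abstract isomorphism $k'\cong\mathbb C$ now gives one smooth complex member that is not universally $\mathrm{CH}_0$-trivial. In a smooth projective family over an irreducible complex base, the existence of one such member implies the same for the very general member [Vo, Theorem 2.1], [CTP, Théorème 2.3]. ∎

## 3. Reference varieties and triangular degenerations

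Write $K_m(L)$ for Milnor $K$-theory modulo $2$. All fields contain $\mathbb C$. Besides the basic properties of norms and residues, we use two facts.

**(K1)** If $\{x_1,\dots,x_m\}\ne0$ in $K_m(L)$, then the Pfister form $\bigotimes_i\langle1,x_i\rangle$ is anisotropic over $L$ [EL, Theorem 3.2].

**(K2)** For a smooth projective curve $\bar C$ over $F$ and $\beta\in K_{m+1}(F(\bar C))$, one has $\sum_zN_{F(z)/F}\,\partial_z\beta=0$, where $z$ runs over the closed points (Weil reciprocity [GS, §7.4]).

Let $T=\operatorname{Spec}\mathbb C[x_1^{\pm1},\dots,x_m^{\pm1}]$. A *monomial* means a Laurent monomial with coefficient $1$. Its *parity* is its exponent vector modulo $2$.

A *test point* is a point $x\in T(L)$, where $(L,v)$ is a complete discretely valued field, such that $\{x_1,\dots,x_m\}\ne0$ in $K_m(L)$. Note that $v$ is trivial on every algebraically closed subfield of $L$.

**Lemma 3.1.** *Let $\mu_1,\dots,\mu_q$ be monomials with distinct parities. At a test point, for all $y_1,\dots,y_q\in L$,*
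$$v\Big(\sum\mu_jy_j^2\Big)=\min_jv(\mu_jy_j^2).$$

*Proof.* The form $\langle\mu_1,\dots,\mu_q\rangle$ is a subform of the Pfister form, so it is anisotropic by (K1). Let $S$ be the sum, and suppose that $v(S)>v(\mu_1y_1^2)$. By Hensel's lemma, $1-S/(\mu_1y_1^2)=\rho^2$ with $\rho\in L^\times$. Then $(\rho y_1,y_2,\dots,y_q)$ is a nonzero isotropic vector, a contradiction. ∎

**Definition 3.2.** Let $c_1,\dots,c_s$ be monomials, with $s\ge1$. A *barrier* for them is a Laurent polynomial $b=\sum_j\mu_jg_j^2$, with monomials $\mu_j$ and $g_j\in\mathbb C[T]$, such that

1. the $c_i$ and the $\mu_j$ together have pairwise distinct parities;
2. every test point with $v(b)\ge v(c_1)$ satisfies $v(x_1)=\dots=v(x_m)=0$.

A barrier for a sequence is also a barrier for each nonempty initial segment. We often use
$$\theta(x)=x^{-1}(1+x)^2=x+2+x^{-1}.$$
Observe that $v(\theta(x))\ge0$ forces $v(x)=0$.

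From now on, $k=\mathbb C\{\!\{\varepsilon\}\!\}$.

**Proposition 3.3.** *If $b$ is a barrier for $c_1,\dots,c_s$, then*
$$R=c_1y_1^2+\dots+c_sy_s^2+\varepsilon b-c_1$$
*is obstructed on $T\times\mathbb A^s$ over $k$.*

*Proof.* Let $U=\{R=0\}$.

*Step 1: the symbol vanishes at infinity.* Let $L\supset k$ be complete and discretely valued. Let $(x,y)\in U(L)$, and assume that $x$ is a test point. As $\varepsilon$ is a square of valuation zero, Lemma 3.1 gives
$$v(c_1)=\min\{v(c_1y_1^2),\dots,v(c_sy_s^2),v(b)\}.$$
By the barrier property, all $x_i$ are units. It follows that all $y_i$ are integral. So at any $L$-point of $U$ where some $x_i^{\pm1}$ or $y_i$ has a pole, the symbol $\{x_1,\dots,x_m\}$ vanishes.

*Step 2: a homomorphism on zero-cycles.* For a field $F\supset k$, define a homomorphism from zero-cycles on $U_F$ to $K_m(F)$ by
$$\varphi(z)=N_{F(z)/F}\{x_1(z),\dots,x_m(z)\}.$$
Let $C\subset U_F$ be an integral closed curve and let $f\in F(C)^\times$. Let $\tilde C$ be the normalization of $C$ and $\bar C$ its smooth compactification. Apply (K2) to $\{f,x_1,\dots,x_m\}$.

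At $z\in\tilde C$ the residue is $\operatorname{ord}_z(f)\{x_1(z),\dots,x_m(z)\}$. These points together contribute $\varphi(\operatorname{div}f)$. At $z\notin\tilde C$, some $x_i^{\pm1}$ or $y_i$ has a pole. Step 1, applied to the completion of $F(C)$ at $z$, shows that the residue is zero. Hence $\varphi(\operatorname{div}f)=0$, and $\varphi$ factors through $\mathrm{CH}_0(U_F)$.

*Step 3: a point with nonzero class.* Take $F=\mathbb C(T)\{\!\{\varepsilon\}\!\}$. Let $P\in U(F)$ have the tautological coordinates $x_i$, and
$$y_1=\sqrt{1-\varepsilon b/c_1},\qquad y_2=\dots=y_s=0.$$
Then $\partial R/\partial y_1\ne0$ at $P$, and $\varphi(P)=\{x_1,\dots,x_m\}$.

If this symbol vanished in $K_m(F)$, it would vanish over some $\mathbb C(T)(\!(\varepsilon^{1/e})\!)$, and hence over the residue field $\mathbb C(T)$. But its iterated residue along $x_1,\dots,x_m$ is $1\in\mathbb Z/2$. Therefore $[P]\ne0$. ∎

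**Proposition 3.4 (triangular degeneration).** *Let $b$ be a barrier for $c_1,\dots,c_s$. Suppose that $f_0,\dots,f_s\in k[T][\eta_1,\dots,\eta_s]$ satisfy*
$$f_0\equiv\varepsilon b-c_1\pmod{\eta_1,\dots,\eta_s},$$
$$f_i\equiv c_i\eta_i^2\pmod{\eta_1,\dots,\eta_{i-1}}\qquad(1\le i\le s).$$
*Then there are constants $\kappa_i\in k\{\!\{\tau\}\!\}$ such that $f_0+\sum\kappa_if_i$ is obstructed on $T\times\mathbb A^s$.*

*Proof.* Put $e_i=3^{s-i}$ and $\kappa_i=\tau^{-2e_i}$. Substitute $\eta_i=\tau^{e_i}y_i$, which is an automorphism over $k\{\!\{\tau\}\!\}$.

The difference $f_i-c_i\eta_i^2$ becomes divisible by $\tau^{3e_i}$, because $e_j\ge3e_i$ for $j<i$. So $\kappa_if_i$ becomes a polynomial in $\tau$ with constant term $c_iy_i^2$. Thus $f_0+\sum\kappa_if_i$ becomes a polynomial in $\tau$ with constant term $R$. Apply Proposition 3.3 and Lemma 2.2. ∎

## 4. Proof of Theorem A

We construct an obstructed system of $r-1$ quadrics and one cubic. If $n<r$, we use the construction with $n$ equations and pad. So assume
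$$n=r-1+s,\qquad 1\le s\le2^r-1.$$

Let $T$ have coordinates $x_1,\dots,x_{r-1},w$. Identify it with the open set $w\ne0$ of the smooth variety
$$x_i\bar x_i=1\qquad(1\le i\le r-1)\tag{4.1}$$
in $\mathbb A^{2r-1}$. The monomials in
$$A_0=\{1,\ w,\ x_1^{\pm1},\dots,x_{r-1}^{\pm1}\}$$
are restrictions of polynomials of degree at most one.

### Chains

For a set $A$ of monomials containing $1$, let $A^e$ be the set of products of $e$ elements of $A$.

Consider a sequence $(a_1,c_1),\dots,(a_s,c_s)$, where each $c_i$ is a monomial and each $a_i$ is a monomial or $0$. Let $A_i$ consist of $A_0$ and the nonzero $a_j$ with $j\le i$. We call the sequence a *chain* if, for every $i$,
$$c_i\in A_{i-1},\qquad c_ia_i\in A_{i-1}^2\cup\{0\},\qquad c_ia_i^2\in A_{i-1}^3\cup\{0\}.\tag{4.2}$$

Given a chain, introduce variables $z_1,\dots,z_s$, and put $\eta_i=z_i-a_i$. The $\eta_i$ are fibre coordinates on $T\times\mathbb A^s$. In the expression
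$$c_iz_i^2-2(c_ia_i)z_i+c_ia_i^2,$$
factor the three coefficients as in (4.2). Replace each factor from $A_0$ by the corresponding polynomial of degree at most one, and each other factor $a_j$ by $z_j$. The result is a polynomial $f_i$ of degree at most three. On $T\times\mathbb A^s$ it satisfies
$$f_i\equiv c_i\eta_i^2\pmod{\eta_1,\dots,\eta_{i-1}}.\tag{4.3}$$

**Lemma 4.1.** *There is a chain of length $2^r-1$ with $c_1=w$ in which the $c_i$ represent each nonzero parity exactly once.*

*Proof.* Start with $(0,w)$. Then add a block for each $j=1,\dots,r-1$ in turn.

Put $\ell=2^{j-1}$. Choose a Hamiltonian path in the cube $(\mathbb Z/2)^{j-1}$ starting at $0$, that is, a Gray code. Say that its step from position $t$ to position $t+1$ changes coordinate $i(t)<j$. Define
$$p_0=x_j^{-1},\qquad p_{t+1}=x_{i(t)}p_t,\qquad q_t=w/p_t.$$

The block consists of the first row of the following table, then the two middle rows for $t=0,\dots,\ell-2$ in turn, and then the last row. We write $i=i(t)$.

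| $a$ | $c$ | $ca$ | $ca^2$ |
|---|---|---|---|
| $q_0=wx_j$ | $p_0$ | $w\cdot1$ | $w\cdot w\cdot x_j$ |
| $p_{t+1}$ | $q_t$ | $w\cdot x_i$ | $(wx_i)\cdot x_i\cdot p_t$ |
| $q_{t+1}$ | $p_{t+1}$ | $w\cdot1$ | $w\cdot x_i^{-1}\cdot q_t$ |
| $0$ | $q_{\ell-1}$ | $0$ | $0$ |

Every factor in the last three columns lies in $A_0$ or is an earlier value of $a$. In particular, $wx_i$ was introduced at the start of block $i<j$. So (4.2) holds.

The values of $c$ in block $j$ are $p_0,q_0,\dots,p_{\ell-1},q_{\ell-1}$. They represent, once each, the parities that are odd in $x_j$ and even in $x_{j+1},\dots,x_{r-1}$. Together with $w$, the blocks give every nonzero parity once. ∎

### The barrier

Take the first $s$ terms of this chain, and put
$$g=1+w+\sum_{i=1}^{r-1}\theta(x_i),\qquad b=g^2.$$
The parity condition for a barrier holds, since no $c_i$ has parity zero. At a test point, Lemma 3.1 gives
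$$v(g)=\min\{0,\ v(w),\ v(\theta(x_1)),\dots,v(\theta(x_{r-1}))\}.$$
If $2v(g)\ge v(w)$, then $0\ge v(w)$ and $2v(w)\ge v(w)$, so $v(w)=0$. Then all $v(\theta(x_i))\ge0$, so all $v(x_i)=0$. Thus $b$ is a barrier.

Set
$$f_0=\varepsilon\Big(1+w+\sum_i(x_i+2+\bar x_i)\Big)^2-w.$$
By (4.3) and Proposition 3.4, some cubic $f_0+\sum\kappa_if_i$ is obstructed on $T\times\mathbb A^s$. By elimination, this cubic and the quadrics (4.1) form an obstructed system in $2r-1+s=n+r$ variables. Proposition 2.3 proves Theorem A. ∎

**Example.** For type $(2,2,3)$ in $\mathbb P^{12}$, the seven cubics are
$$\begin{aligned}
f_1&=wz_1^2, & f_2&=\bar x_1z_2^2-2wz_2+w^2x_1,\\
f_3&=z_2z_3^2, & f_4&=\bar x_2z_4^2-2wz_4+w^2x_2,\\
f_5&=z_4z_5^2-2wx_1z_5+z_2x_1\bar x_2,\quad & f_6&=z_5z_6^2-2wz_6+w\bar x_1z_4,\\
f_7&=z_6z_7^2.
\end{aligned}$$

**Remark 4.2.** The method also gives a short proof of the known case where some $d_i\ge4$ [BBPZ], [LX], for $n\ge10$. We include it to make Corollary D self-contained.

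Take $m\ge4$ and $A_0=\{1,x_1,\dots,x_m\}$, with no quadric equations. Replace the exponents $1,2,3$ of $A_{i-1}$ in (4.2) by $2,3,4$, so that the $f_i$ have degree at most four. Start with $(x_1^{-1},x_1^2)$. For $i=2,\dots,m$, append
$$(x_{i-1}x_i,\ x_{i-1}^{-1}x_i),\qquad(x_i^{-1},\ x_{i-1}x_i^2).$$
Then append none, one or both of $(0,x_1x_2x_3)$ and $(0,x_1x_2x_4)$. Put
$$b=x_1^2\Big(\theta(x_m)+x_m\sum_{i\le m-2}\theta(x_i)+x_1\theta(x_{m-1})\Big).$$
All the parities involved are distinct. By Lemma 3.1, $v(b)\ge v(x_1^2)$ forces first $x_m$, then $x_1,\dots,x_{m-2}$, and then $x_{m-1}$ to be units. So $b$ is a barrier.

Replacing each $x_i^{-1}$ in $\varepsilon b-x_1^2$ by its $z$-variable gives a quartic $f_0$. Proposition 3.4 yields obstructed quartics of dimensions $3m-2$, $3m-1$ and $3m$. Now pad and apply Proposition 2.3.

## 5. Proof of Theorem B(1)

If $n<r-1$, we use the construction with $n+1\ge4$ equations and pad. So assume
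$$n=r-2+s,\qquad1\le s\le r+1.$$

Let $T$ have coordinates $x_1,x_2,z_1,\dots,z_{r-3}$, and put $t_a=x_1x_2/z_a$. Let $c_1,\dots,c_s$ be the first $s$ terms of
$$x_1x_2,\quad1,\quad x_1,\quad x_2,\quad t_1,\dots,t_{r-3}.$$
Define
$$b=\sum_{a=1}^{r-3}\big(t_ax_1+t_ax_2+z_a(1+x_1+x_2)^2\big).$$

The monomials $t_a,\ t_ax_1,\ t_ax_2,\ z_a$ have the parities of $x_1x_2z_a,\ x_2z_a,\ x_1z_a,\ z_a$. So the parity condition for a barrier holds.

At a test point, put $\nu=\min\{0,v(x_1),v(x_2)\}$. Lemma 3.1 gives $v(1+x_1+x_2)=\nu$. If $v(b)\ge v(x_1x_2)$, the same lemma gives
$$\nu\le\max\{v(x_1),v(x_2)\}\le v(t_a)\le2\nu\le0$$
for every $a$. Hence $\nu=0$, and $x_1$, $x_2$ and all $t_a$ are units. So $b$ is a barrier.

The function $R$ of Proposition 3.3 can be written as
$$R=x_1x_2y_1^2+q_0+x_1q_1+x_2q_2+\sum_at_ap_a,$$
where $q_0,q_1,q_2,p_a$ are polynomials of degree at most two in $x_1,x_2$, the $z_a$, and $y_2,\dots,y_s$. For this we write $z_a(1+x_1+x_2)^2$ as $1+x_1+x_2$ times a quadratic polynomial.

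Introduce variables $u_0,u_1,u_2,v_1,\dots,v_{r-3}$. Consider the following $r$ equations of degree at most two over $k\{\!\{\tau\}\!\}$:
$$\begin{aligned}
z_av_a&=p_a\qquad(1\le a\le r-3),\\
u_1&=x_1u_0+\tau^2q_2,\\
u_2&=x_2u_0-\tau^2\Big(q_1+x_2\sum_av_a\Big),\\
0&=u_1u_2+x_2u_1-x_1u_2+\tau^2q_0.
\end{aligned}$$
The number of variables is $(r-1)+(s-1)+r=n+r$.

Over $T$, the first $r-1$ equations eliminate the $v_a$, $u_1$ and $u_2$. Put $u_0=\tau y_1$ and $q_1'=q_1+x_2\sum_ap_a/z_a$. The right side of the last equation, divided by $\tau^2$, becomes
$$(x_1y_1+\tau q_2)(x_2y_1-\tau q_1')+q_0+x_1q_1'+x_2q_2.$$
At $\tau=0$ this is $R$. The system is therefore obstructed, by Proposition 3.3, Lemma 2.2 and elimination. Proposition 2.3 completes the proof. ∎

## 6. Proof of Theorem B(2)

Each monomial multiplier in our construction costs a bounded number of equations. To pass a linear bound, we produce many more parities than there are multipliers.

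**Proposition 6.1.** *Let $t\ge2$ and $h=\lfloor(4/3)^{t/2}\rfloor$. For every $n$ with*
$$t+h\le n\le t+h2^t,$$
*there is an obstructed system of $r'\le5\cdot2^t$ polynomials of degree at most two in $n+r'$ variables.*

*Proof.* Let $T$ have coordinates $x_1,\dots,x_t,\xi_1,\dots,\xi_h$. Write $[t]=\{1,\dots,t\}$, and $x^E=\prod_{j\in E}x_j$ for $E\subset[t]$.

*Step 1: a small set of multipliers.* Choose subsets $I_1,\dots,I_{h+1}\subset[t]$ independently and uniformly at random. For $i<l$, put
$$W_{il}=\big\{\xi_i\,x^E/x^{E'}\ :\ E\subset I_i\cap I_l,\ \ E'\subset[t]\setminus(I_i\cup I_l)\big\}.$$
Its size is $2^{t-|I_i\triangle I_l|}$, which has expectation $(3/2)^t$. We can therefore fix the $I_i$ so that $W=\bigcup_{i<l}W_{il}$ satisfies
$$|W|\le\binom{h+1}2(3/2)^t\le h^2(3/2)^t\le2^t.$$

For nonempty $C\subset[t]$, define
$$a_{C,l}=x^{C\cap I_l}\quad(l\le h+1),\qquad g_{C,i}=\xi_i/x^{C\setminus I_i}\quad(i\le h).$$
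For $j\in C$, the exponent of $x_j$ in $g_{C,i}a_{C,l}$ is $1$ if $j\in I_i\cap I_l$, is $-1$ if $j\notin I_i\cup I_l$, and is $0$ otherwise. Consequently
$$g_{C,i}a_{C,l}\in W\quad\text{for }i<l,\tag{6.1}$$
$$c_{C,i}:=g_{C,i}a_{C,i}\ \text{ has the parity of }\ \xi_ix^C.\tag{6.2}$$

*Step 2: a triangular system.* Choose integers $0\le h_C\le h$, for nonempty $C\subset[t]$, with $\sum_Ch_C=n-t-h$. This is possible by the assumption on $n$. Introduce a variable $y_*$ and variables $y_{C,l}$ for $1\le l\le h_C+1$, subject to
$$\sum_{l=1}^{h_C+1}a_{C,l}\,y_{C,l}=0\qquad\text{for each }C.\tag{6.3}$$
Each equation eliminates $y_{C,h_C+1}$. The result is $T\times\mathbb A^s$, with $s=1+\sum h_C$. Order its fibre coordinates with $y_*$ first, followed by the blocks $y_{C,1},\dots,y_{C,h_C}$ in any order of the sets $C$.

Put $f_*=y_*^2$. For $i\le h_C$, put
$$f_{C,i}=-y_{C,i}\sum_{l=i+1}^{h_C+1}g_{C,i}a_{C,l}\,y_{C,l}.\tag{6.4}$$
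By (6.3),
$$f_{C,i}=y_{C,i}\sum_{l\le i}g_{C,i}a_{C,l}\,y_{C,l}\equiv c_{C,i}\,y_{C,i}^2\pmod{y_{C,1},\dots,y_{C,i-1}}.$$

By (6.2), the monomials $1$, $c_{C,i}$, $x_j$ and $\xi_i$ have pairwise distinct parities. Lemma 3.1 then shows that
$$b=\sum_j\theta(x_j)+\sum_i\theta(\xi_i)$$
is a barrier for the sequence consisting of $c_1=1$ and the $c_{C,i}$.

Apply Proposition 3.4 with $f_0=\varepsilon b-1$. By (6.1) and (6.4), the resulting obstructed function has the form
$$\kappa y_*^2+\sum_{\mu\in W}\mu\,Q_\mu+\varepsilon b-1.\tag{6.5}$$
Here $\kappa$ is a constant, and each $Q_\mu$ is a quadratic form in the $y_{C,l}$ with constant coefficients.

*Step 3: quadratic equations.* Let $\mathcal M=W\cup\{x^E:E\subset[t]\}$. Impose the following equations.

1. Add variables $\bar x_j,\bar\xi_i$, with $x_j\bar x_j=1$ and $\xi_i\bar\xi_i=1$.
2. Add a variable $X_\mu$ for each $\mu\in\mathcal M$. Set $X_1=1$ and $X_{\xi_i}=\xi_i$. Every other $\mu$ equals $x_j^{\pm1}\mu'$, where $\mu'\in\mathcal M$ involves fewer variables. Accordingly set $X_\mu=x_jX_{\mu'}$ or $X_\mu=\bar x_jX_{\mu'}$.
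3. Impose (6.3), with each $a_{C,l}$ replaced by its $X$-variable.
4. Add a variable $u_\mu$ for each $\mu\in W$, with $u_\mu=Q_\mu$.

All these equations have degree at most two. In the order given, each is solved for one new variable with invertible coefficient. So their differentials are independent, and their zero scheme is $T\times\mathbb A^s$, of dimension $n+1$. On it, (6.5) is the restriction of the quadratic polynomial
$$\kappa y_*^2+\sum_{\mu\in W}X_\mu u_\mu+\varepsilon\sum_j(x_j+2+\bar x_j)+\varepsilon\sum_i(\xi_i+2+\bar\xi_i)-1.$$

By elimination, adding this polynomial gives an obstructed system. The number of equations is at most
$$(t+h)+2\cdot2^t+(2^t-1)+2^t+1\le5\cdot2^t,$$
since $t+h\le2^t$. ∎

Now let $3\le n\le r^\gamma/33$. This forces $r\ge20$. Put $t=\lfloor\log_2(r/5)\rfloor\ge2$, so that $5\cdot2^t\le r<10\cdot2^t$. Then
$$h2^t\ge\tfrac12\,2^{\gamma t}>\tfrac12(r/10)^\gamma>r^\gamma/33\ge n.$$
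If $n\ge t+h$, apply Proposition 6.1, pad to $r$ equations, and use Proposition 2.3. Otherwise $n<t+h\le r$, and part (1) applies. This proves Theorem B. ∎

Proposition 2.3 requires only upper bounds on the degrees. So Theorem B holds for every multidegree with all $d_i\ge2$.

## 7. Rational members and the corollaries

We recall a classical construction.

**Lemma 7.1.** *Let $r\ge2$ and $n\ge2r-2$. A general intersection $Y\subset\mathbb P^{n+r}$ of $r$ quadrics containing a fixed $(r-1)$-plane $\Lambda$ is smooth and rational.*

*Proof.* Choose coordinates $u_1,\dots,u_r,y_0,\dots,y_n$ with $\Lambda=\{y=0\}$. The equations of $Y$ are
$$\sum_iL_{ji}(y)u_i+q_j(y)=0\qquad(1\le j\le r),$$
with general linear forms $L_{ji}$ and quadratic forms $q_j$.

By Bertini's theorem, $Y$ is smooth away from $\Lambda$. Along $\Lambda$, the Jacobian is a general $r\times(n+1)$ matrix of linear forms in $u$. It drops rank in codimension $n-r+2>\dim\Lambda$, hence nowhere. So $Y$ is a smooth complete intersection, and in particular irreducible.

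Where $\det(L_{ji}(y))\ne0$, the equations determine $u$ uniquely from $y$. Thus projection from $\Lambda$ is a birational map $Y\dashrightarrow\mathbb P^n$. ∎

If $r\ge2$ and $n\ge r(r+1)/2-1$, every intersection of $r$ quadrics in $\mathbb P^{n+r}$ contains an $(r-1)$-plane [DM, Théorème 2.1]. Lemma 7.1 then gives the rationality statement quoted in the introduction.

*Proof of Corollary C.* We have $r\ge4$ and $n\in\{2r-2,2r-1\}$. The members are Fano by adjunction and have Picard rank one by the Lefschetz theorem. Lemma 7.1 gives rational members, and Theorem B(1) gives stably irrational ones. ∎

*Proof of Corollary D.* If $n\le9$, then $\sum(d_i-1)\ge\frac12\sum d_i\ge n+1$. So $X$ has a nonzero canonical form and is not even unirational.

Let $n\ge10$. If some $d_i\ge4$, apply Remark 4.2. Otherwise $r\ge20n^{5/6}$, so $r^\gamma\ge20^{6/5}n>33n$. Theorem B(2), in the form stated at the end of §6, applies. ∎
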